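\documentclass[a4paper,11pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{exmpl}{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\block}[1]{p^{(#1)}}

\title{Intervals in the Spectra of Cayley Graphs of Grigorchuk's Groups and Other Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schreier graphs of Grigorchuk's group are coded by simple Toeplitz words, and their anisotropic Laplacians have Cantor spectrum of measure zero. This paper shows that the Cayley graphs behave in the opposite way. For every group in Grigorchuk's family, every generating set and all positive symmetric weights, the spectrum contains an explicit interval. An interval is also present for every finitely generated amenable group in which a subgroup of finite index has infinite pro-$p$ completion. The reason is a divisibility rule for the number of characters above a spectral gap. This rule determines the spectrum completely for an open set of anisotropic weights, and for the standard Cayley graphs of the Gupta--Sidki groups and of all spinal groups of prime power degree. Finally, every torsion Grigorchuk group is embedded into a four-generated group of intermediate growth where the obstruction disappears: its $C^*$-algebra is approximately finite-dimensional, and its generic convolution operator has Cantor spectrum.
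\end{abstract}

\tableofcontents

\section{Introduction}

A group acting on a rooted tree gives rise to two kinds of graphs, the Schreier graphs of the action and the Cayley graph. For Grigorchuk's groups the former are essentially lines, and their spectral theory has been reduced to that of Toeplitz subshifts. The latter have intermediate growth, and no such reduction is available. The present work determines how much of the spectral picture survives the passage from the Schreier graphs to the group.

\paragraph{Toeplitz subshifts and Schreier graphs.}
Grigorchuk's groups \cite{Gri84} are generated by four involutions $a,b,c,d$. The weighted Laplacians on their Schreier graphs are the images of
\[ H = ta+ub+vc+wd \]
in the corresponding permutation representations. The isotropic case $u=v=w$ goes back to \cite{BG00}. In \cite{GLN18} these operators were identified, for the first Grigorchuk group, with Jacobi operators over a Toeplitz subshift. For positive weights with $u,v,w$ not all equal, the spectrum turned out to be a Cantor set of Lebesgue measure zero. The subshifts of the whole family were analysed in \cite{Sel20}, and Cantor spectrum was obtained in \cite{GLNS22} whenever the Jacobi coefficients are aperiodic.

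\paragraph{Spectra of Cayley graphs.}
Whether a Cayley graph can have Cantor spectrum is an open problem, see \cite{DG18,GNP22}. A finitely generated amenable group with a finite index subgroup that maps onto $\Z$ is no candidate, since Floquet theory produces an interval. Torsion groups have no such subgroup, and by the results above Grigorchuk's group is a natural candidate. In the isotropic case its Cayley graph has the same spectrum as its Schreier graphs, namely two intervals \cite{DG17,DG18,GNP22}. In the anisotropic case it was only known that the spectrum contains the Cantor set of the Schreier graphs, see \cite{GS21}. For spinal groups on trees of degree at least three, the Schreier spectrum is a Cantor set together with isolated points, and the spectrum of the Cayley graph was left open in \cite{GNP22} even for equal weights.

\paragraph{Projections in group $C^*$-algebras.}
Each spectral gap yields a projection in the group $C^*$-algebra, so Cantor spectrum requires many projections. The algebra has real rank zero if operators with finite spectrum are dense among its self-adjoint elements. This holds for approximately finite-dimensional (AF) algebras, and hence for locally finite groups. Effros \cite{Eff82} conjectured that only locally finite groups have an AF algebra. For nilpotent groups \cite{Kan93}, for finitely generated elementary amenable groups \cite{Sca17} and for further classes \cite{Mou23}, real rank zero is known to force local finiteness. These results rely on elements of infinite order and do not apply to torsion groups.

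\paragraph{Content of the paper.}
Section~\ref{sec:groups} fixes the notation. Section~\ref{sec:intervals} contains the main results. Theorem~\ref{thm:grig} states that for a self-adjoint convolution operator on one of Grigorchuk's groups, an energy lies in the spectrum whenever an odd number of the eight characters of the group take a larger value on the operator. In particular, \emph{no weighted Cayley graph of these groups has Cantor spectrum}. The proof is elementary. Theorem~\ref{thm:general} extends the conclusion to all finitely generated amenable groups which virtually have an infinite pro-$p$ completion, now using the Baum--Connes conjecture. Explicit spectra are derived in Subsection~\ref{subsec:explicit}.

Section~\ref{sec:AF} shows that such obstructions do not extend to all groups of intermediate growth. We add two points to the finite Schreier graphs and one generator to the group. The result is an infinite, finitely generated group with AF algebra (Theorem~\ref{thm:AF}), so Effros' conjecture fails among finitely generated groups. Generic convolution operators on this group have Cantor spectrum. They have complex weights and infinite support, and we do not decide whether some Cayley graph has Cantor spectrum.

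\section{Grigorchuk's Groups and Their Operators}
\label{sec:groups}

In the first subsection we recall the groups and their description by Toeplitz blocks. The second one introduces the ranks by which spectral gaps will be studied.

\subsection{Groups and Toeplitz Blocks}

Let $B=\{1,b,c,d\}$ be the Klein four-group and let $\pi_x,\pi_y,\pi_z\colon B\to\Z/2\Z$ be its three non-zero homomorphisms. Every element of $B$ is annihilated by at least one of them. Fix a sequence $\xi\in\{x,y,z\}^{\mathbb N}$ that is not eventually constant. On $\{0,1\}^{\mathbb N}$, let $a$ change the first digit, and let $s\in B$ fix $1^\infty$ and act by
\[ s(1^{k-1}0\,\omega)=1^{k-1}0\;a^{\pi_{\xi_k}(s)}(\omega)\qquad(k\ge1). \]
The group $G_\xi=\langle a,B\rangle$ is infinite and of intermediate growth, hence amenable. If all three letters occur infinitely often in $\xi$, then it is a $2$-group \cite{Gri84}. The first Grigorchuk group belongs to $\xi=xyzxyz\ldots$

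An element $g$ of a wreath product $K\wr\Sym(X)$ consists of a \emph{root permutation} $\bar g$ of $X$ and of \emph{sections} $g|_v\in K$ for $v\in X$. It is \emph{rooted} if all sections are trivial. For $k\in K$ we write $k_{[v]}$ for the element with trivial root permutation whose only non-trivial section is $k$ at $v$.

The blocks of the Toeplitz subshift associated to $\xi$ are the palindromes $\block{0}=a$ and $\block{k}=\block{k-1}\xi_k\block{k-1}$. The following description is well known, cf.\ \cite{GLN18,Sel20}.

\begin{prop}\label{prop:line}
The set $\{0,1\}^m$ can be enumerated as $0,\ldots,2^m-1$, from $\alpha=1^{m-1}0$ to $\beta=1^m$, such that the following holds. The element $a$ is rooted and exchanges $2i$ with $2i+1$. An element $s\in B$ fixes $\alpha$ and $\beta$. For even $j$ with $0<j<2^m$ and $\ell=\block{m-1}(j)$, it exchanges $j-1$ and $j$ if $\pi_\ell(s)=1$ and fixes both otherwise. Its sections are $a^{\pi_{\xi_m}(s)}$ at $\alpha$ and $s$ (for the shifted sequence) at $\beta$, and are trivial elsewhere.
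\end{prop}

\begin{proof}
For $m=1$ this is the definition. On level $m+1$, the last digit changes only if an element with $\pi_{\xi_m}(s)=1$ is applied at $\alpha$. So we obtain two copies of the previous path, joined at $\alpha$ by an edge with label $\xi_m$, and the new ends are $\beta0$ and $\beta1$.
\end{proof}

A \emph{character} is a homomorphism to the unit circle $\mathbb T$. The parity of the number of vertices on level $k$ at which an automorphism exchanges the two children is a homomorphism. For $k=0$ it detects $a$, and for $k\ge1$ it vanishes on $a$ and restricts to $\pi_{\xi_k}$ on $B$. Since $\xi$ contains two different letters, $G_\xi$ has exactly eight characters, those of $\langle a\rangle\times B$.

\subsection{Convolution Operators and Ranks}

Let $C^*(G)$ be the full $C^*$-algebra of a countable group $G$, and let $\tau(\sum h_g g)=h_1$ be its canonical trace. If $G$ is amenable, then $C^*(G)$ acts faithfully on $\ell^2(G)$ and $\tau$ is faithful. In this case the spectrum $\sigma(H)$ of $H\in C^*(G)$ is its spectrum as an operator on the Cayley graph, and it contains the spectrum of $\rho(H)$ for every unitary representation $\rho$. A \emph{Markov operator} is an element $M=\sum\mu(g)g$, where $\mu$ is a symmetric probability measure whose support generates $G$. If $1$ is an eigenvalue of $\rho(M)$, then the eigenvector is $G$-invariant.

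If $H=H^*$ and $E\in\mathbb R\setminus\sigma(H)$, then $q=1_{(E,\infty)}(H)$ is a projection in $C^*(G)$. For a finite-dimensional $\rho$, the rank of $\rho(q)$ is the number of eigenvalues of $\rho(H)$ above $E$. Given a finite quotient $Q$ of $G$, let $r_q(Q)$ be the rank of $q$ on $\ell^2(Q)$. Then
\begin{equation}\label{eq:ranks}
r_q(Q)=\sum_{\rho\in\widehat Q}\dim\rho\cdot\rk\rho(q).
\end{equation}
If $Q$ is a $p$-group, then all these dimensions are powers of $p$, and therefore
\begin{equation}\label{eq:cong}
r_q(Q)\equiv\#\{\chi\text{ character of }Q:\chi(q)=1\}\pmod p .
\end{equation}

\section{Intervals in the Spectrum}
\label{sec:intervals}

Our strategy is to show that the left hand side of \eqref{eq:cong} is divisible by $p$ once $Q$ is large enough. We do this first by hand for Grigorchuk's groups and then by index theory in general. The third subsection lists the spectra that can be read off.

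\subsection{A Parity Rule for Grigorchuk's Groups}

The torsion groups $G_\xi$ have no continuous families of characters, not even on subgroups of finite index. Their standard covers (see \cite{BGH13}) do, and every projection lifts to one of these covers.

\begin{prop}\label{prop:parity}
For every projection $q\in C^*(G_\xi)$, the number of characters $\chi$ with $\chi(q)=1$ is even.
\end{prop}

\begin{proof}
Let $P=\langle a\rangle*B$. For each $k$, a homomorphism $P\to P\wr\Sym(2)$ is defined by sending $a$ to the rooted transposition and $s\in B$ to $(a^{\pi_{\xi_k}(s)},s)$. Composing these maps for $k=1,\ldots,n$ gives a homomorphism $P\to P\wr T_n$, where $T_n$ is the automorphism group of the binary tree of depth $n$. Let $P_n$ be its image. There are surjections $P\to P_n\to P_{n+1}\to G_\xi$.

An element of $P$ of length $l\ge2$ in $a,b,c,d$ has sections of length at most $(l+1)/2<l$. Thus all its sections on a sufficiently deep level lie in $\{1,a,b,c,d\}$. Since $a,b,c,d$ act non-trivially for every shift of $\xi$, an element that is trivial in $G_\xi$ is trivial in some $P_n$. Hence $G_\xi=\varinjlim P_n$ and $C^*(G_\xi)=\varinjlim C^*(P_n)$. So there are $n$ and a projection $q'\in C^*(P_n)$ whose image has distance less than $1$ from $q$. The groups $P$, $P_n$ and $G_\xi$ have the same eight characters, and $\chi(q')=\chi(q)$ for each of them.

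The commutator subgroup $[P,P]$ is free and has index $8$. Put
\[ N=[P_n,P_n]\cap[P,P]^{2^n}. \]
This is a normal subgroup of $P_n$, and $P_n/N$ is a finite $2$-group. As $P_n$ is infinite, $N$ is non-trivial, so one of the coordinate projections maps it onto a non-trivial free group. Moreover, $N$ is finitely generated. Therefore the quotient $L$ of $N/[N,N]$ by its torsion subgroup is a lattice of positive rank.

The $2$-group $P_n/N$ acts on the non-trivial finite $2$-group $\Hom(L,\{\pm1\})$, so it fixes a non-trivial element $\eta$. We regard $\eta$ as a character of $N$. Its kernel $N'$ has index two in $N$ and is normal in $P_n$, and
\[ \ell^2(P_n/N')=\Ind_N^{P_n}1\;\oplus\;\Ind_N^{P_n}\eta . \]
The torus $\Hom(L,\mathbb T)$ contains a path from $1$ to $\eta$. Along this path the induced representations vary continuously on a fixed finite-dimensional space, so the rank of $q'$ is constant. Hence $q'$ has the same rank on both summands, and $r_{q'}(P_n/N')$ is even. All eight characters factor through the $2$-group $P_n/N'$, and \eqref{eq:cong} yields the claim.
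\end{proof}

\begin{thm}[Intervals for Grigorchuk's groups]\label{thm:grig}
Let $H\in C^*(G_\xi)$ be self-adjoint, and let $\mu_1\ge\ldots\ge\mu_8$ be the values of the eight characters at $H$. Then
\[ [\mu_8,\mu_7]\cup[\mu_6,\mu_5]\cup[\mu_4,\mu_3]\cup[\mu_2,\mu_1]\subseteq\sigma(H). \]
In particular, the spectrum of every Markov operator on $G_\xi$ contains the interval $[\mu_2,1]$, and $\mu_2<1$.
\end{thm}

\begin{proof}
All $\mu_j$ lie in $\sigma(H)$. If some $E\in(\mu_{2j},\mu_{2j-1})$ did not, then exactly $2j-1$ characters would take the value $1$ at the projection $1_{(E,\infty)}(H)$. This contradicts Proposition~\ref{prop:parity}. At a Markov operator, only the trivial character takes the value $1$.
\end{proof}

\begin{rem}
The inequality $\mu_2<\mu_1$ is stable under small perturbations of $H$. Hence $C^*(G_\xi)$ does not have real rank zero.
\end{rem}

\subsection{Amenable Groups with Infinite Pro-\texorpdfstring{$p$}{p} Completion}

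In general there are no convenient covers, and we use two results from index theory instead.
\begin{enumerate}
\item[(i)] For a countable amenable group $G$, the Baum--Connes assembly map is surjective \cite{HK01}. By the geometric description of its domain in \cite{BHS10}, every class in $K_0(C^*(G))$ is therefore the equivariant index of a $G$-invariant twisted Dirac operator $D$ on a manifold $Z$ with a proper cocompact $G$-action.
\item[(ii)] If a group $N$ acts freely, properly and cocompactly on $Z$ and preserves $D$, then the $L^2$-index of $D$ with respect to $N$ equals the Fredholm index of the induced operator on $N\backslash Z$ \cite{Ati76}.
\end{enumerate}
The next proposition is a direct combination of the two. The idea of comparing the two indices on deep finite covers is due to Higson, who used it to show that certain projections do not come from the assembly map, see \cite{HLS02,WY12}.

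\begin{prop}\label{prop:index}
Let $G$ be a countable amenable group and $q\in C^*(G)$ a projection. There is a finite set $F\subseteq G\setminus\{1\}$ such that
\[ r_q(G/N)=[G:N]\,\tau(q) \]
for every normal subgroup $N$ of finite index that is disjoint from $F$.
\end{prop}

\begin{proof}
Represent $[q]$ by an operator $D$ on $Z$ as in (i). The point stabilisers are finite and fall into finitely many conjugacy classes. Let $F$ consist of the non-trivial elements of one stabiliser from each class. A normal subgroup $N$ that avoids $F$ acts freely on $Z$.

We evaluate the equivariant index in the two usual ways (cf.\ \cite{Luc02}). The representation $\ell^2(G/N)$ maps it to the Fredholm index of $D$ on the closed manifold $N\backslash Z$, so this index is $r_q(G/N)$. The trace $\tau$ maps it to the $L^2$-index of $D$ with respect to $G$, so the $L^2$-index with respect to $N$ is $[G:N]\tau(q)$. Now apply (ii).
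\end{proof}

For a finitely generated group $G_0$ and a prime $p$, set $N_0=G_0$ and $N_{i+1}=[N_i,N_i]N_i^p$. These subgroups are characteristic and have $p$-power index. Every normal subgroup of $p$-power index contains one of them. Thus $G_0$ has infinite pro-$p$ completion if and only if $[G_0:N_i]\to\infty$.

\begin{prop}\label{prop:div}
Let $G$ be finitely generated and amenable, and let $G_0$ be a normal subgroup of finite index with infinite pro-$p$ completion. For every projection $q\in C^*(G)$ and every $k$, the rank $r_q(G/N_i)$ is divisible by $p^k$ for all large $i$.
\end{prop}

\begin{proof}
We may pass to the amenable quotient $G/\bigcap_iN_i$ and to the image of $q$, so assume $\bigcap_iN_i=\{1\}$. Then some $N_j$ avoids the set $F$ from Proposition~\ref{prop:index}. Hence $r_q(G/N_i)=[N_j:N_i]\,r_q(G/N_j)$ for $i\ge j$, and $[N_j:N_i]$ is a power of $p$ that tends to infinity.
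\end{proof}

\begin{thm}[Intervals for amenable groups]\label{thm:general}
Let $G$ be a finitely generated amenable group and $p$ a prime.
\begin{enumerate}
\item[(a)] Assume that $G$ has finite abelianisation and infinite pro-$p$ completion. If $H\in C^*(G)$ is self-adjoint and $E\in\mathbb R\setminus\sigma(H)$, then the number of characters $\chi$ of $p$-power order with $\chi(H)>E$ is divisible by $p$.
\item[(b)] Assume that some subgroup of finite index in $G$ has infinite pro-$p$ completion. Then the spectrum of every Markov operator on $G$ contains an interval $[1-\varepsilon,1]$ with $\varepsilon>0$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Take $G_0=G$ and $q=1_{(E,\infty)}(H)$. For large $i$, the characters of $G/N_i$ are precisely the characters of $G$ of $p$-power order. So the claim follows from \eqref{eq:cong} and Proposition~\ref{prop:div}.

(b) Let $G_0$ be the normal core of the given subgroup. Its image in the pro-$p$ completion of that subgroup is dense in an open subgroup, so $G_0$ has infinite pro-$p$ completion as well. Let $M$ be a Markov operator. For a character $\chi$ of $G_0$, put $\rho_\chi=\Ind_{G_0}^G\chi$. By Frobenius reciprocity, $1$ is a simple eigenvalue of $\rho_\chi(M)$ if $\chi$ is trivial, and it is no eigenvalue otherwise.

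If $G_0$ has infinite abelianisation, then there is a path from the trivial character to a non-trivial one. Along it, the largest eigenvalue of $\rho_\chi(M)$ moves continuously from $1$ to a smaller value, and we are done.

Otherwise $G_0$ has finitely many characters. Choose $\varepsilon>0$ such that no $\rho_\chi(M)$ has an eigenvalue in $[1-\varepsilon,1)$. Assume that some $E$ in this interval is not in $\sigma(M)$, and put $q=1_{(E,\infty)}(M)$. Induction in stages gives
\[ r_q(G/N_i)=\sum_{\rho\in\widehat{G_0/N_i}}\dim\rho\cdot\rk\,(\Ind_{G_0}^G\rho)(q). \]
The terms with $\dim\rho>1$ are divisible by $p$. Among the others, the trivial character contributes $1$ and the rest contribute $0$. Thus $r_q(G/N_i)\equiv1\pmod p$ for all $i$, which contradicts Proposition~\ref{prop:div}.
\end{proof}

Higher powers of $p$ show that, typically, intervals are present throughout the spectrum.

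\begin{thm}[Generic spectrum]\label{thm:generic}
Let $G$ be an infinite, finitely generated, residually finite, amenable $p$-group. For all $H$ in a dense $G_\delta$-set of self-adjoint elements of $C^*(G)$, the spectrum $\sigma(H)$ is the closure of its interior.
\end{thm}

\begin{proof}
Let $\mathcal R$ be the set of irreducible representations of finite quotients of $G$. A member of dimension $p^k$ is induced from a character of a subgroup of index $p^k$. There are finitely many such subgroups and their abelianisations are finite, so $\mathcal R$ has finitely many members of each dimension.

Consider those $H$ for which every $\rho(H)$ with $\rho\in\mathcal R$ has simple spectrum, and for which these spectra are pairwise disjoint. These are countably many open conditions. Each is dense, since $C^*(G)$ maps onto the direct sum of any finitely many of the corresponding matrix algebras. Fix such an $H$.

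The faithful trace $\tau$ is the pointwise limit of the normalised traces on $\ell^2(G/N_i)$. Hence the eigenvalues of the matrices $\rho(H)$ are dense in $\sigma(H)$. Let $E$ be an eigenvalue of $\rho(H)$, with $\dim\rho=p^k$, and assume that $E$ is not in the closure of the interior of $\sigma(H)$. Then there are $E_-<E<E_+$ outside of $\sigma(H)$ such that $(E_-,E_+)$ contains no other eigenvalue from a member of $\mathcal R$ of dimension at most $p^k$. For $q=1_{(E_-,E_+)}(H)$, formula \eqref{eq:ranks} gives $r_q(G/N_i)\equiv p^k\pmod{p^{k+1}}$ for all large $i$. This contradicts Proposition~\ref{prop:div}.
\end{proof}

\subsection{Application: Explicit Spectra}
\label{subsec:explicit}

Consider $H=ta+ub+vc+wd$ on $G_\xi$, with real weights and $t\ne0$. The eigenvalues of $ub+vc+wd$ are
\[ e_1=u+v+w,\quad e_2=u-v-w,\quad e_3=-u+v-w,\quad e_4=-u-v+w . \]
For $E\in\mathbb R$ we define $\nu(E)=\#\{j:|E-e_j|<|t|\}$.

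\begin{coro}\label{coro:aniso}
Let $E$ be different from the numbers $e_j\pm t$, which all lie in $\sigma(H)$. Then $E\in\sigma(H)$ if $\nu(E)\in\{1,3\}$, and $E\notin\sigma(H)$ if $\nu(E)\in\{0,4\}$. In particular:
\begin{enumerate}
\item[(a)] If at least two of $u,v,w$ are non-zero, then $\sigma(H)$ contains an interval.
\item[(b)] If $|t|\le\min\{|u\pm v|,|u\pm w|,|v\pm w|\}$, then $\sigma(H)=\bigcup_{j=1}^4\big[e_j-|t|,\,e_j+|t|\big]$.
\end{enumerate}
\end{coro}

\begin{proof}
The characters take the values $e_j\pm t$, and the number of these values above $E$ is congruent to $\nu(E)$ modulo $2$. So Theorem~\ref{thm:grig} covers odd $\nu(E)$. Put $K=ub+vc+wd-E$. If $\nu(E)=0$, then $\|K^{-1}\|^{-1}>|t|$, and if $\nu(E)=4$, then $\|K\|<|t|$. In both cases $ta+K$ is invertible.

The $e_j$ coincide in pairs only if two of $u,v,w$ vanish. In case (a) there is thus a largest value $e$ that occurs an odd number of times among them, and $\nu$ is odd just below $e+|t|$. In case (b) the $e_j$ have mutual distances at least $2|t|$, so $\nu\le1$.
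\end{proof}

\begin{exmpl}
For the first Grigorchuk group and $(t,u,v,w)=(1,1,2,4)$, the Schreier graphs have Cantor spectrum of measure zero. The Cayley graph has spectrum $[-6,-2]\cup[0,2]\cup[6,8]$. For $u=v=w$ the value $\nu=2$ does not occur, and $(1,1,1,1)$ gives the spectrum $[-2,0]\cup[2,4]$ found in \cite{DG17,DG18}. Energies with $\nu(E)=2$ are not decided by the corollary.
\end{exmpl}

\begin{coro}\label{coro:two}
Let $G$ be an amenable group with infinite pro-$p$ completion that is generated by two finite $p$-groups $A_1,A_2$, where $A_1\cap A_2=\{1\}$ and $n_1=|A_1|\le n_2=|A_2|$. The adjacency operator of the Cayley graph with respect to $(A_1\cup A_2)\setminus\{1\}$ has spectrum
\[ [-2,\;n_1-2]\cup[n_2-2,\;n_1+n_2-2]. \]
\end{coro}

\begin{proof}
The operator is $H-2$, where $H=n_1q_1+n_2q_2$ and $q_j$ is the projection that averages over $A_j$. From $0\le n_1q_1\le n_1$ we get $\sigma(H)\subseteq\{0,n_2\}+[0,n_1]$. The abelianisation of $G$ is a finite $p$-group, so Theorem~\ref{thm:general}(a) applies to all characters.

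For $E\in(n_2,n_1+n_2)$, only the trivial character satisfies $\chi(H)>E$. For $E\in(0,n_1)$, the number of such characters is $m_1+m_2-1$, where $m_j$ counts the characters that are trivial on $A_j$. The $m_j$ are powers of $p$. If $m_j=1$, then $A_j$ maps onto the abelianisation of every finite $p$-quotient of $G$, hence onto that quotient, and the completion is finite. Thus $m_1+m_2-1\equiv-1\pmod p$, and both intervals lie in $\sigma(H)$.
\end{proof}

\begin{exmpl}
The spinal groups of \cite{GNP22} are generated by $\Z/k\Z$ and $(\Z/k\Z)^m$ and act on the $k$-ary tree by cyclic permutations at each vertex. They are infinite, and they are amenable by \cite{JNS16}. If $k$ is a power of $p$, then they are residually finite $p$-groups, so Corollary~\ref{coro:two} gives the spectrum of their Cayley graphs. For $k=2$ this is a theorem of \cite{GNP22}. The corollary also covers the Gupta--Sidki groups. For instance, simple random walk on the Fabrykowski--Gupta group and on the Gupta--Sidki $3$-group has spectrum $[-\frac12,1]$.
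\end{exmpl}

\section{A Finitely Generated Group with Generic Cantor Spectrum}
\label{sec:AF}

From now on, all three letters occur infinitely often in $\xi$. We first enlarge $G_\xi$ to a group $\Gamma$ that decomposes as a wreath product over alternating groups, a feature familiar from \cite{Neu86}. Then we count how often points cross a Toeplitz block. This count is used in the third subsection to approximate $\Gamma$ by finite groups in operator norm.

\subsection{Construction of the Group}

Choose $0=k_0<k_1<\ldots$ such that $\xi_{k_n+1},\ldots,\xi_{k_{n+1}-1}$ contain all three letters. Let $L_n=\{0,\ldots,\beta\}$ be the path from Proposition~\ref{prop:line} for $m=k_{n+1}-k_n\ge4$ and for the sequence $\xi$ shifted by $k_n$. It has edges with each of the labels $x,y,z$. Its ends are called $\alpha=0$ and $\beta$ for every $n$. We add two points and put
\[ X_n=L_n\cup\{h,h'\},\qquad Y_n=X_0\times\ldots\times X_{n-1}. \]
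Transformations $a_n$, $s_n$ (for $s\in B$) and $r_n$ of $X_n\times X_{n+1}\times\ldots$ are defined recursively. All sections that are not mentioned are trivial.
\begin{itemize}
\item $a_n$ is rooted. It acts on $L_n$ like $a$ and fixes $h$ and $h'$.
\item $s_n$ acts on $L_n$ like $s$. It exchanges $h$ and $h'$ if this permutation of $L_n$ is odd, and fixes them otherwise. Its sections are $s_{n+1}$ at $\beta$ and $a_{n+1}^{\pi(s)}$ at $\alpha$, where $\pi=\pi_{\xi_{k_{n+1}}}$.
\item $r_n$ has the root permutation $(\alpha\;h\;h')$ and the section $r_{n+1}$ at $\beta$.
\end{itemize}
All root permutations are even. We set $D_n=\langle b_n,c_n,r_n\rangle$, $\Gamma_n=\langle a_n,D_n\rangle$ and $\Gamma=\Gamma_0$. The group $\Gamma$ has four generators and is residually finite.

\begin{prop}\label{prop:structure}
\begin{enumerate}
\item[(a)] The subgroup $\langle a_0,b_0,c_0\rangle$ is isomorphic to $G_\xi$.
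\item[(b)] The groups $D_n$ are finite, and their orders are bounded by a constant $C$.
\item[(c)] $\Gamma_n=\Gamma_{n+1}\wr\Alt(X_n)$ holds for all $n$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The subgroup acts on $L_0\times L_1\times\ldots$ as $G_\xi$. Its elements and their sections have even root permutations that preserve $L_n$, and trivial sections at $h,h'$. So they are determined by this action.

(b) The group $D_n$ fixes $\beta\beta\ldots$. Any other point has the form $\beta\ldots\beta v\omega$ with $v\neq\beta$. If $v\in\{\alpha,h,h'\}$, then its orbit lies in $\beta\ldots\beta\,\{\alpha,h,h'\}\{\omega,a\omega\}$. Otherwise it has at most two points. So $D_n$ is a three-generated subgroup of a power of $\Sym(6)$, and such groups have bounded order.

(c) Let $R_n$ be the normal closure of $r_n$ in $\Gamma_n$, and let $\gamma_v$ be the rooted $3$-cycle $(v\;h\;h')$. Choose $s\in B$ that exchanges $1$ and $2$. Since the block is a palindrome, $s$ also exchanges $\beta-1$ and $\beta-2$. Conjugating $r_n$ by $1$, $a_n$ and $s_na_n$ gives
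\[ \gamma_0\,(r_{n+1})_{[\beta]},\qquad\gamma_1\,(r_{n+1})_{[\beta-1]},\qquad\gamma_2^{\pm1}(r_{n+1})_{[\beta-2]}. \]
These elements lie in the direct product of the rooted group $\Alt\{0,1,2,h,h'\}$ and an abelian group, and they generate a subgroup that projects onto the first factor. Its commutator subgroup is that factor, so $\gamma_0\in R_n$. The word that walks along the path from $0$ to $v$ has trivial sections at $0,h,h'$, and it conjugates $\gamma_0$ to $\gamma_v^{\pm1}$. The $\gamma_v$ generate $\Alt(X_n)$. Hence $R_n$ contains the rooted group $\Alt(X_n)$, and in particular $a_n$.

Let $K$ consist of those $g\in\Gamma_{n+1}$ with $g_{[v]}\in\Gamma_n$ for one, and hence for all, $v\in X_n$. It contains $r_{n+1}$. Conjugation by the elements $s_n$, at $v=\beta$ and $v=\alpha$, shows that $K$ is normalised by all $s_{n+1}$ and by $a_{n+1}$. So $K$ contains $R_{n+1}$ and thus $a_{n+1}$. Removing the root permutation and the section at $\alpha$ from $s_n$, we get $s_{n+1}\in K$. Therefore $K=\Gamma_{n+1}$.
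\end{proof}

\subsection{Counting Runs}

Let $S=\{a,b,c,d,r,r^{-1}\}$. A word $W$ over $S$ acts in every $\Gamma_n$, one letter after the other. We follow a point $v\in X_n$ during this process. If a letter $s\ne a$ is applied while the point is at $\beta$, we record $s$. If a letter $s\in B$ with $\pi(s)=1$ is applied while it is at $\alpha$, we record $a$. The recorded word $W|_v$ represents the section at $v$. No cancellations are made. By iteration we obtain $W|_v$ for $v\in Y_n$.

A \emph{run} is a maximal non-empty subword without the letter $a$, and $\varrho(W)$ denotes the number of runs. The next estimate is a variant of Grigorchuk's contraction argument \cite{Gri84}, in the form of the traverses counted in \cite{BNZ22}.

\begin{prop}\label{prop:runs}
There are constants $C_n$ such that every word $W$ satisfies
\[ \sum_{v\in Y_n}\varrho(W|_v)\le\Big(\frac23\Big)^n\varrho(W)+C_n . \]
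\end{prop}

\begin{proof}
It suffices to prove $\sum_{v\in X_n}\varrho(W|_v)\le\frac23\varrho(W)+|X_n|$ for each $n$ and to iterate. Every run of $W|_v$ except the first one directly follows a recorded $a$. Between these two records the point travels from $\alpha$ to $\beta$, which we call a passage. The passages of one point are disjoint in time. So we have to show that there are at most $\frac23\varrho(W)$ passages in total.

For $\ell\in\{x,y,z\}$, fix an edge $\{j-1,j\}$ with label $\ell$. It divides $X_n$ into $X^-=\{h,h',0,\ldots,j-1\}$ and $X^+=\{j,\ldots,\beta\}$. The letters $a,r,r^{-1}$ preserve both parts, and $r$ fixes $j-1$ and $j$. For a run of $W$, let $s$ be the product of its letters from $B$. The run as a whole moves exactly one point from $X^-$ to $X^+$ if $\pi_\ell(s)=1$, and none otherwise. Runs preserve $\{\alpha,h,h'\}$ and fix $\beta$, so each passage contains a complete run that moves its point from $X^-$ to $X^+$. Thus the number of passages is at most the number of runs with $\pi_\ell(s)=1$. Each run has this property for at most two letters $\ell$, and averaging over $\ell$ finishes the proof.
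\end{proof}

\begin{coro}
The group $\Gamma$ has intermediate growth.
\end{coro}

\begin{proof}
Words with $\varrho$ runs represent at most $(2C)^{\varrho+1}$ elements of $\Gamma_n$. An element of length at most $R$ is determined by its permutation of $Y_n$ and by its sections. By Proposition~\ref{prop:runs}, there are at most
\[ |Y_n|!\;(R+1)^{|Y_n|}\,(2C)^{(2/3)^nR+C_n+|Y_n|} \]
such elements. As $n$ is arbitrary, the growth is subexponential. It is not polynomial, because $\Gamma$ contains $G_\xi$.
\end{proof}

\subsection{Approximation by Finite Groups}

Fix $n\ge1$. Let $\kappa\in\Gamma_n$ be the rooted $3$-cycle $(h\;\beta\;h')$ and let $o=\beta\ldots\beta\in Y_n$. By Proposition~\ref{prop:structure}(c), the group $\Gamma$ contains $\kappa_{[v]}$ for all $v\in Y_n$. We identify the letters of $S$ with the generators of $\Gamma$.

We show that conjugating $D_0$ by $\kappa_{[o]}$, while leaving $a$ unchanged, can almost be achieved by a single unitary. Slowly varying unitaries of this kind go back to Berg \cite{Ber75}, and an AF crossed product by the dihedral group was found in \cite{Kum88}. Here the unitary has to vary slowly for all points of $Y_n$ simultaneously. We obtain it from a supremum over paths, as in the construction of sub-actions in ergodic optimisation.

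\begin{prop}\label{prop:gauge}
There is a unitary $U\in\C[\Gamma]$ such that, in $C^*(\Gamma)$ and with $\varepsilon_n=4\pi(2/3)^n$,
\[ \|a-UaU^*\|\le\varepsilon_n\qquad\text{and}\qquad\|s-U\kappa_{[o]}^{-1}\,s\,\kappa_{[o]}U^*\|\le\varepsilon_n\quad\text{for }s\in S\setminus\{a\}. \]
\end{prop}

\begin{proof}
Put $\theta=2\pi/3$ and $\delta=2(2/3)^n$. The elements $\kappa_{[v]}$ generate $(\Z/3\Z)^{Y_n}$. We identify the algebra of this group with the functions on the set $\Omega=\{0,1,2\}^{Y_n}$ of labellings, such that $\kappa_{[v]}$ becomes $\lambda\mapsto e^{i\theta\lambda_v}$. The group $\Gamma$ acts on $\Omega$ by $(g\lambda)_{gv}=\lambda_v$.

For $s\in S$, let $J(s)$ be the set of those $v\in Y_n$ for which $s|_v$ is not the empty word. Then $J(a)$ is empty. For $s\ne a$, the set $J(s)$ consists of $o$, where $s$ is recorded, and possibly of $\beta\ldots\beta\alpha$, where $a$ is recorded. The letter $s$ fixes all points of $J(s)=J(s^{-1})$. For $v\notin J(s)$ we have $s\kappa_{[v]}s^{-1}=\kappa_{[sv]}$. Hence
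\begin{equation}\label{eq:conj}
(sfs^{-1})(\lambda)=f(s^{-1}\lambda)\qquad\text{if $f$ does not depend on the labels in }J(s).
\end{equation}

We call $(\lambda,s,\lambda')$ a \emph{step} if $\lambda'_{sv}=\lambda_v$ for all $v\notin J(s)$. Its \emph{cost} is $\lambda'_o-\lambda_o$ if $s\neq a$, and $0$ if $s=a$. Consider a path of $R$ consecutive steps, and let $W$ be the word of its letters. The label carried by a point that starts at $v$ changes only when a letter of $W|_v$ is recorded. The cost of a step with $s\ne a$ is the change of the label of the point that records $s$. So the costs that belong to one run of $W|_v$ telescope to a difference of two labels, which is at most $2$. By Proposition~\ref{prop:runs}, the path has total cost at most $\delta R+2C_n$. Therefore
\[ \Phi(\lambda)=\sup\{\text{total cost}-\delta\cdot\text{length}:\text{paths that end in }\lambda\} \]
is finite. Appending a step gives $\Phi(\lambda')\ge\Phi(\lambda)+\text{cost}-\delta$. The reversed triple $(\lambda',s^{-1},\lambda)$ is a step with the opposite cost. Consequently
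\begin{equation}\label{eq:phi}
|\Phi(\lambda')-\Phi(\lambda)-\text{cost}|\le\delta\qquad\text{for every step }(\lambda,s,\lambda').
\end{equation}

Now fix $s$, and suppose that $\Theta\colon\Omega\to\mathbb R$ changes by at most $\delta$ along every step with the letter $s$. We claim that
\begin{equation}\label{eq:comm}
\|se^{i\theta\Theta}s^{-1}-e^{i\theta\Theta}\|\le3\theta\delta=\varepsilon_n .
\end{equation}
Let $\lambda^\circ$ arise from $\lambda$ by setting the labels in $J(s)$ to zero, and put $\Theta^\circ(\lambda)=\Theta(\lambda^\circ)$. Both $(\lambda,s,s\lambda)$ and $(\lambda^\circ,s,s\lambda)$ are steps, so $|\Theta-\Theta^\circ|\le2\delta$. By \eqref{eq:conj}, the element $se^{i\theta\Theta^\circ}s^{-1}$ is the function $\lambda\mapsto e^{i\theta\Theta((s^{-1}\lambda)^\circ)}$. Since $((s^{-1}\lambda)^\circ,s,\lambda)$ is a step, this function differs from $e^{i\theta\Theta}$ by at most $\theta\delta$. This proves \eqref{eq:comm}.

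Set $U=e^{i\theta\Phi}$. By \eqref{eq:phi}, we can apply \eqref{eq:comm} to $\Theta=\Phi$ for $s=a$. For $s\ne a$ we can apply it to $\Theta(\lambda)=\Phi(\lambda)-\lambda_o$, and then $e^{i\theta\Theta}=U\kappa_{[o]}^{-1}$. These are the two claimed estimates.
\end{proof}

\begin{thm}[AF property]\label{thm:AF}
The group $\Gamma$ is four-generated, residually finite and of intermediate growth, it contains $G_\xi$, and $C^*(\Gamma)$ is an AF algebra.
\end{thm}

\begin{proof}
Only the last claim remains. Since $a_n$ fixes $h$, the rooted element $\kappa a_n\kappa^{-1}$ fixes $\beta$. So does $D_n$, whose sections lie in $D_{n+1}$ at $\beta$ and in $\langle a_{n+1}\rangle$ elsewhere. Hence
\begin{equation}\label{eq:finite}
\langle\kappa a_n\kappa^{-1},D_n\rangle\subseteq D_{n+1}\times\big(\langle a_{n+1}\rangle\wr\Sym(X_n\setminus\{\beta\})\big).
\end{equation}
This group is finite, and so is its conjugate $\langle a_n,\kappa^{-1}D_n\kappa\rangle$. The latter contains all sections on $Y_n$ of the generators of $F_n=\langle a_0,\kappa_{[o]}^{-1}D_0\kappa_{[o]}\rangle$. Therefore $F_n$ is finite.

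By Proposition~\ref{prop:gauge}, every generator of $\Gamma$ lies within $\varepsilon_n$ of a unitary in the finite-dimensional algebra $U\C[F_n]U^*$. An element of length $R$ thus lies within $R\varepsilon_n$ of this algebra. As $\varepsilon_n\to0$, every finite subset of $C^*(\Gamma)$ is arbitrarily close to a finite-dimensional subalgebra. By Bratteli's characterisation \cite{Bra72}, a separable $C^*$-algebra with this property is AF.
\end{proof}

\subsection{Application: Cantor Spectrum and Locally Finite Models}

The first consequence should be compared with Theorem~\ref{thm:generic}, which applies to the subgroup $G_\xi$.

\begin{coro}
For all $H$ in a dense $G_\delta$-set of self-adjoint elements of $C^*(\Gamma)$, the spectrum of $H$ on $\ell^2(\Gamma)$ is a Cantor set of Lebesgue measure zero.
\end{coro}

\begin{proof}
The spectrum of a self-adjoint element depends continuously on it in the Hausdorff metric. So for each $k$ the following two conditions are open: $\sigma(H)$ has measure less than $1/k$, and every point of $\sigma(H)$ has another one at distance less than $1/k$.

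Elements with finite spectrum are dense, and they satisfy the first condition. A minimal projection $q$ of the AF algebra $C^*(\Gamma)$ would satisfy $qC^*(\Gamma)q=\C q$. It would then be minimal in the von Neumann algebra of $\Gamma$, which is impossible for an infinite group. Hence every eigenvalue of an element with finite spectrum can be split by a small perturbation, and the second condition is dense as well. Baire's theorem yields the claim.
\end{proof}

\begin{coro}
There is a countable locally finite group $\Lambda$ with $C^*(\Gamma)\cong C^*(\Lambda)$.
\end{coro}

\begin{proof}
Let $P_n=\langle a_n\rangle*D_n$. The recursion defines homomorphisms $\varphi_n\colon P_n\to P_{n+1}\wr\Alt(X_n)$. Let $A_n$ be the iterated wreath product of the groups $\Alt(X_j)$ that acts on $Y_n$, and put $\Pi_n=P_n\wr A_n$. Applying $\varphi_n$ in each coordinate gives maps $\Pi_n\to\Pi_{n+1}$. By Proposition~\ref{prop:structure}(c), there are compatible surjections $\Pi_n\to\Gamma$.

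A change between $a$ and another letter in $W|_v$ requires at least two such changes in $W$, because the point has to travel between $\alpha$ and $\beta$. So on a deep level $m$, all sections of a given element lie in $\langle a_m\rangle\cup D_m$. This set embeds into $\Gamma_m$, and it follows that $\Gamma=\varinjlim(\Pi_n,\varphi_n)$.

Let $\psi_n$ agree with $\varphi_n$ on $D_n$ and send $a_n$ to $\kappa\varphi_n(a_n)\kappa^{-1}$. The inclusion \eqref{eq:finite} holds in $P_{n+1}\wr\Sym(X_n)$ too, so $\psi_n$ has finite image. Hence $\Lambda=\varinjlim(\Pi_n,\psi_n)$ is locally finite. Join $1$ to $\kappa$ by a path of unitaries in $\C[\langle\kappa\rangle]$, and conjugate $\varphi_n(a_n)$ by it in each coordinate. This is a homotopy between the two $*$-homomorphisms $C^*(\Pi_n)\to C^*(\Pi_{n+1})$. They therefore induce the same map on $K_0$. By continuity of $K_0$, the algebras $C^*(\Gamma)$ and $C^*(\Lambda)$ have isomorphic ordered $K_0$-groups with order unit. Both are AF, so they are isomorphic by Elliott's classification \cite{Ell76}.
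\end{proof}

\begin{rem}
In particular, finite generation of an amenable group cannot be read off from its $C^*$-algebra. For the problem of Cantor spectrum, Theorem~\ref{thm:general} shows that no subgroup of finite index in an amenable example can have an infinite pro-$p$ completion. The groups $\Gamma$ are candidates that the methods of Section~\ref{sec:intervals} cannot exclude.
\end{rem}

\end{document}
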